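\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Sp}{\Omega^{\mathrm{spin}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rem}{Remark}

\begin{document}
\title[Positive scalar curvature on open manifolds]{Topology of complete spin manifolds with positive scalar curvature in dimensions at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete metrics of positive scalar curvature, with no uniform lower bound, on open spin manifolds of dimension $n\geq 5$. The manifolds have finitely many ends, each with a stable fundamental group. This group may be, for example, free abelian with torsion-free image in the fundamental group of the manifold. For $n\leq 7$ we prove that such a metric exists if and only if the double of a compact core has positive scalar curvature. Equivalently, the manifold arises by surgeries of codimension at least three from a manifold of uniformly positive scalar curvature and finitely many products of $\R^2$ with closed Ricci-flat manifolds. The same holds for all $n\geq5$ when the group of the double satisfies the Gromov--Lawson--Rosenberg conjecture, and in particular for simply connected manifolds. The metric can be chosen with quadratic decay at the critical constant $(n-1)/n$.
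\end{abstract}

\maketitle

\section{Introduction}

We write $\kappa_g$ for the scalar curvature of a metric $g$, and call it \emph{uniformly positive} if $\inf\kappa_g>0$. On open manifolds, positivity and uniform positivity lead to different topology. The product $\R^2\times T^{n-2}$ has a complete metric with $\kappa>0$, but none with $\kappa\geq1$ \cite{GL3}. Yau \cite[Problem 27]{Yau} raised the following problem in dimension three.

\vspace{2mm}
\emph{Which manifolds carry a complete metric of positive scalar curvature?}
\vspace{2mm}

For uniformly positive scalar curvature, the orientable $3$-manifolds in question are the possibly infinite connected sums of spherical manifolds and copies of $S^2\times S^1$. This is due to Wang \cite{Wang} and Gromov \cite{Gr}, following work of Bessi\`eres, Besson and Maillot \cite{BBM}. The uniform bound was replaced by other geometric assumptions in \cite{BGS, Chen, CLX}, and a classification without it is given in the recent preprint \cite{3M}.

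In dimensions at least five, closed manifolds are studied through surgery and the Dirac operator \cite{GL2, SY, St1}; see \cite{MWXYZ} for the present state of that theory. Chang, Weinberger and Yu \cite{CWY} adapted these methods to uniformly positive scalar curvature on open manifolds. Without the uniform bound there are many obstructions \cite{GL3, Ce, CRZ, RW} and some constructions of ends \cite{Lott}. Our aim is to match obstructions with constructions for a large class of manifolds, which we now describe.

\begin{definition}\label{core}
A \emph{core} of a connected open manifold $X$ is the first term of an exhaustion $W=W_0\Subset W_1\Subset\cdots$ by compact connected smooth domains with the following property. Each component of $W_{i+1}\setminus\Int W_i$ has exactly two boundary components, one in $\p W_i$ and one in $\p W_{i+1}$, and both inclusions induce isomorphisms of fundamental groups.
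\end{definition}

The components $N_1,\dots,N_m$ of $\p W$ correspond to the ends of $X$. We put
\[\pi=\pi_1(X)=\pi_1(W),\qquad G_j=\pi_1(N_j),\qquad \Gamma=\pi_1(DW),\]
where $DW$ is the double of $W$. Recall that a right-angled Artin group is given by finitely many \emph{standard generators}, the only relations being that certain pairs of them commute.

\begin{definition}\label{adm}
The $j$-th end is \emph{admissible} if $G_j=P_j*A_j$, where $A_j$ is a right-angled Artin group, $P_j$ is arbitrary, and the kernel of $G_j\to\pi$ is the normal closure of a set $S_j$ of standard generators of $A_j$.
\end{definition}

\begin{rem}
\textbf{(a)} The interior of a compact manifold with boundary has a core. For $n\geq5$, so does every manifold with finitely many ends whose fundamental groups at infinity are stable and finitely presented \cite{Si1}. Its Betti numbers may be infinite.

\noindent\textbf{(b)} An end is admissible if $G_j$ is free abelian with torsion-free image in $\pi$. It is also admissible if $G_j$ is a right-angled Artin group with trivial image, or if $G_j\to\pi$ is injective.
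\end{rem}

Infinite connected sums are replaced by the following operation. A \emph{round of surgery} on an $n$-manifold removes a locally finite family of disjoint tubes $S^{n-q}\times D^q$ with $q\geq3$, and glues in copies of $D^{n-q+1}\times S^{q-1}$. The value $q=n+1$ is allowed, and adds a disjoint sphere. An \emph{infinite surgery} is a finite sequence of rounds.

\begin{theorem}\label{A}
Let $X$ be a connected open spin manifold of dimension $n\geq5$, with a core $W$ and admissible ends. Consider the following statements.
\begin{itemize}
\item[(1)] $X$ has a complete metric of positive scalar curvature.
\item[(2)] The closed manifold $DW$ has a metric of positive scalar curvature.
\item[(3)] $X$ is obtained by infinite surgery from a disjoint union
\[Y_0\amalg(\R^2\times Q_1)\amalg\dots\amalg(\R^2\times Q_l),\]
where $Y_0$ has finitely many components and a complete metric of uniformly positive scalar curvature, and each $Q_i$ is closed and Ricci-flat.
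\item[(4)] $X$ has a complete metric of positive scalar curvature with
\[\liminf_{x\to\infty}\,\kappa(x)\,d(x_0,x)^2\geq\frac{n-1}{n}.\]
\item[(5)] The Rosenberg index $\alpha(DW)\in KO_n(C^*_r\Gamma)$ is zero.
\end{itemize}
Then $(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(1)\Rightarrow(5)$. If $n\leq7$, the statements \textnormal{(1)--(4)} are equivalent. If $\Gamma$ satisfies the Gromov--Lawson--Rosenberg conjecture in dimension $n$, all five are equivalent.
\end{theorem}

Thus the manifolds $\R^2\times Q$ play the part of the open solid torus in dimension three. In the range of the equivalence, they account for the whole difference between positive and uniformly positive scalar curvature.

Gromov \cite[Section 3.6.1]{Gr} conjectured that there is a critical constant for quadratic decay. Below it, every manifold satisfying (1) should have a metric with that decay, and above it the decay should force the existence of a uniformly positive metric. For the second half and the threshold $(n-1)/n$, see \cite{BGS, Chen, WZ}. The implication $(1)\Rightarrow(4)$ proves the first half, including the endpoint, in the range of the equivalence.

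The next two results have no upper bound on the dimension.

\begin{corollary}\label{B}
Let $X$ be as in Theorem \ref{A}.
\begin{itemize}
\item[(a)] If $X$ is simply connected, it has a complete metric of positive scalar curvature if and only if $\alpha(N_j)=0$ in $KO_{n-1}(\mathrm{pt})$ for every $j$.
\item[(b)] If $X$ has one end and $G_1\to\pi$ is onto, it has such a metric.
\end{itemize}
\end{corollary}

For instance, let $n\geq5$ and take any simply connected compact spin manifold with boundary $T^{n-1}$. Its interior has a complete metric with $\kappa>0$, while it has none with $\kappa\geq 1$ by \cite[Section 7]{GL3}.

\begin{corollary}\label{C}
Let $X$ be as in Theorem \ref{A}, and let $J$ be a closed simply connected spin $8$-manifold with $\hat A(J)=1$. Suppose that the real Baum--Connes assembly map of $\Gamma$ is injective. Then $X\times J^k$ has a complete metric of positive scalar curvature for some $k\geq0$ if and only if $\alpha(DW)=0$.
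\end{corollary}

These results do not classify all open manifolds. We do not treat non-spin manifolds or ends that are not admissible, and for $n\geq8$ we do not prove $(1)\Rightarrow(2)$ for arbitrary $\Gamma$. Some condition on the ends is to be expected: a $3$-dimensional handlebody of genus two satisfies (2), but its interior does not satisfy (1) \cite{3M}.

\subsection{Doubles and \texorpdfstring{$\mu$}{mu}-bubbles}
When $\kappa\geq1$, stability of a $\mu$-bubble gives positive scalar curvature on its boundary, and this is how the decomposition in \cite{Wang} is found. When $\kappa$ is merely positive this fails, as $\R^2\times T^{n-2}$ shows. We use the region enclosed by the bubble instead. Comparison with its subsets gives a trace inequality, which allows a conformal change to a metric with $\kappa>0$ and mean convex boundary. Doubling then yields (2). The restriction $n\leq7$ comes only from the regularity of the bubble.

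\subsection{Idea of the construction}
Suppose that (2) holds. The covering of $DW$ that corresponds to $\pi\subset\Gamma$ has uniformly positive scalar curvature and contains $W$. Outside $W$, however, it sees only the images of the groups $G_j$ in $\pi$. We show that its difference from $X$, in proper spin bordism, is a sum of products $\R^2\times T^k\times F$. By theorems of Stolz and Joyce, $F$ can be taken to be Ricci-flat or of positive scalar curvature. A proper version of the Gromov--Lawson bordism argument then gives (3).

\vspace{2mm}
The sections have the following contents.
\begin{itemize}
\item Section 2 collects background and converts proper bordisms into infinite surgeries.
\item Section 3 derives the necessary conditions (2) and (5).
\item Section 4 constructs the decomposition (3).
\item Section 5 builds the metrics in (4).
\item Section 6 proves Theorem \ref{A} and its corollaries.
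\end{itemize}

\section{Open manifolds and infinite surgery}

From now on $X$ is a connected open spin manifold of dimension $n\geq5$ with a core $W$. Admissibility is needed only in Section 4.

\subsection{Closed manifolds}
Let $M$ be a closed spin $n$-manifold with a map to $B\Gamma$. Its Rosenberg index $\alpha(M)\in KO_n(C^*_r\Gamma)$ is the index of the $Cl_n$-linear Dirac operator twisted by the flat Mishchenko bundle. It depends only on the class of $M$ in $\Sp_n(B\Gamma)$. The Gromov--Lawson--Rosenberg conjecture for $\Gamma$ in dimension $n$ says that a connected $M$ with $\pi_1(M)=\Gamma$ and $\alpha(M)=0$ has a metric of positive scalar curvature. It holds for many groups and fails for some; see \cite{RS}.

\begin{theorem}[Bordism theorem, see \cite{RS}]\label{bordism}
Let $M$ be a closed connected spin manifold of dimension $n\geq5$. If its class in $\Sp_n(B\pi_1(M))$ has a representative of positive scalar curvature, then $M$ has a metric of positive scalar curvature.
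\end{theorem}

\begin{lemma}\label{RF}
Every class in $\Sp_k$ is represented by a finite disjoint union of closed manifolds, each of which is Ricci-flat or has positive scalar curvature. If the $\alpha$-invariant of the class is zero, no Ricci-flat components are needed.
\end{lemma}

\begin{proof}
Joyce \cite{Joyce} constructed closed $8$-manifolds $J$ with holonomy $\mathrm{Spin}(7)$. They are Ricci-flat and have $\hat A(J)=1$. The $\alpha$-invariants of $J^i$, $J^i\times S^1$, $J^i\times T^2$ and $J^i\times K3$, with non-bounding spin structures on the circles, generate the groups $KO_k(\mathrm{pt})$, $k\geq0$. After subtracting such manifolds we may assume $\alpha=0$. If $k\leq4$, the class is then zero. If $k\geq5$, it has a simply connected representative, and this has positive scalar curvature by Stolz's theorem \cite{St1}.
\end{proof}

\subsection{Proper bordism}\label{model}
Let $B=\coprod_jBG_j$, and choose a map $B\to B\pi$ inducing the homomorphisms $G_j\to\pi$. Let $T$ be the space obtained by attaching $B\times[0,\infty)$ to $B\pi$ along $B\times\{0\}$. The second coordinate defines a \emph{height} $\tau:T\to[0,\infty)$.

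There is a classifying map $f:X\to T$ with $\{\tau f\leq i+1\}=W_i$ and $\{\tau f=i+1\}=\p W_i$. By Definition \ref{core} and van Kampen's theorem, it has the following property.
\begin{itemize}
\item[\textbf{(P)}] For integers $0\leq a<b$, the map $f:(\tau f)^{-1}[a,b]\to\tau^{-1}[a,b]$ is a bijection on components and an isomorphism on their fundamental groups.
\end{itemize}

We call a map to $T$ \emph{proper} if its composition with $\tau$ is proper. Proper spin bordism of manifolds over $T$ is defined accordingly. Let $Y$ be a spin $n$-manifold without boundary, with a proper map to $T$ transverse to height $1$. Its part of height at most $1$ defines a class
\[[Y]\in\Sp_n(B\pi,B):=\Sp_n(\tau^{-1}[0,1],\tau^{-1}(1)).\]

\begin{lemma}\label{trunc}
If $[Y]=[Y']$, then $Y$ and $Y'$ are properly spin bordant over $T$.
\end{lemma}

\begin{proof}
Write $Y=K\cup_NE$, where $K$ and $E$ are the parts of height at most $1$ and at least $1$. On $E$ write the map as $(\beta,\tau)$, with $\beta:E\to B$. Consider
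\[(Y\times[0,1])\cup(E\times[1,\infty)).\]
Map the first piece to $T$ through $Y$, and the second by $(y,s)\mapsto(\beta(y),\tau(y)+s-1)$. After smoothing corners, this is a proper bordism from $Y$ to $K\cup(N\times[1,\infty))$. So we may assume that $Y$ and $Y'$ have cylindrical ends. A compact relative bordism between their truncations has a side boundary $V$ lying over $B$. Attaching $V\times[1,\infty)$ to it finishes the proof.
\end{proof}

\subsection{From bordism to surgery}
The next proposition follows the scheme of \cite{GL2}, with attention to local finiteness.

\begin{proposition}\label{surgery}
If $[Y]=[X]$, then $X$ is obtained from $Y$ by infinite surgery.
\end{proposition}

\begin{proof}
Let $F:Z\to T$ be a proper spin bordism from $X$ to $Y$. Choose a locally finite handle decomposition of $Z$ on $X\times[0,1]$, ending with a collar of $Y$, in which the handles are attached in order of index. Such a decomposition comes from a smooth triangulation; compare \cite{Si2}. Let $Z_0$ be the union of $X\times[0,1]$ and the handles of index at most $2$, and let $L_0$ be its upper boundary. Read from the side of $Y$, a handle of index $q$ is a surgery of codimension $q$. Hence $L_0$ is obtained from $Y$ by infinite surgery. It remains to pass from $L_0$ to $X$.

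The heights of the handles tend to infinity. By (P), the paths and homotopies chosen below can be taken with heights tending to infinity as well. All families are therefore locally finite, and the extensions of $F$ are proper.

\vspace{1mm}
\noindent\textbf{Step 1}: Cancel the $0$-handles.

Join the image in $T$ of each $0$-handle to a point of $f(X)$ by a path. Attach a corresponding new $1$-handle to $L_0$, compatibly with orientations, with one foot on the $0$-handle and the other on $X\times\{1\}$. The spin structure and $F$ extend. The union of $X\times[0,1]$, the $0$-handles and the new $1$-handles is again $X\times[0,1]$. We obtain a bordism $Z_1$ built on $X\times[0,1]$ with $1$- and $2$-handles only. Its upper boundary $L_1$ comes from $L_0$ by a round of surgery of codimension $n$. After a proper homotopy, $F(x,s)=f(x)$ on $X\times[0,1]$.

\vspace{1mm}
\noindent\textbf{Step 2}: Cancel the $1$-handles.

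By (P), the image of the core of each $1$-handle is homotopic, with fixed endpoints, to the image of an arc in $X$. Push this arc off the feet of the $1$-handles, except at its endpoints, and close it up along the boundary of its handle. The resulting circle is null-homotopic in $T$. It meets the belt sphere of its own handle once and misses those of the other $1$-handles. By general position these circles are embedded, disjoint, and miss the attaching regions of the old $2$-handles. Thus they lie in $L_1$.

Attach a new $2$-handle along each circle, with the framing for which the spin structure extends. The map $F$ extends too. The new handles cancel the $1$-handles, in pairwise disjoint regions. We obtain a spin bordism $Z_2$ built on $X\times[0,1]$ with $2$-handles only. Its upper boundary $L_2$ comes from $L_1$ by a round of surgery of codimension $n-1$.

\vspace{1mm}
\noindent\textbf{Step 3}: Undo the $2$-handles.

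The attaching circles in $X$ bound a proper family of discs in $T$. By (P) they bound a locally finite family of discs in $X$. Since $n\geq5$, these discs can be made embedded and disjoint. Each disc forms a $2$-sphere together with the core of its handle, and this sphere has trivial normal bundle because $Z_2$ is spin. So every handle is attached with the trivial framing, and $L_2$ is the connected sum of $X$ with a locally finite family of copies of $S^2\times S^{n-2}$. Surgery on one sphere $S^2\times\{\mathrm{pt}\}$ in each copy returns $X$. Its codimension is $n-2\geq3$.
\end{proof}

\section{\texorpdfstring{$\mu$}{mu}-bubbles, Dirac operators and the double}

In this section $g$ is a complete metric on $X$ with $\kappa>0$.

\subsection{Large domains}
Let $\hat X=(X\times\R)\setminus(\Int W\times(-1,1))$. Its boundary is $DW$. The inclusions $W\subset X$ and $\p W\subset X\setminus\Int W$ are bijections on components and isomorphisms on fundamental groups. Hence $\pi_1(\hat X)=\Gamma$ by van Kampen's theorem. For a compact smooth domain $\Omega$ with $W\subset\Int\Omega$, we regard $D\Omega=\p(\Omega\times[-2,2])$ as a hypersurface of $\hat X$. The region between the two doubles shows that
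\begin{equation}\label{doubles}
[D\Omega]=[DW]\quad\text{in }\Sp_n(B\Gamma).
\end{equation}

\begin{lemma}\label{psi}
There are a connected, relatively compact, smooth open domain $U\supset W$ and a smooth function $\psi\geq0$ on $U$ such that $\psi=0$ near $W$, $\psi\to\infty$ at $\p U$, and
\begin{equation}\label{ineq}
\kappa+\psi^2-2|\nabla\psi|>0.
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth proper function $\rho$, bounded below, with $|\nabla\rho|\leq1$ and $\rho<0$ on $W$. Choose a smooth $\eta:\R\to[0,1]$ with $\eta=0$ on $(-\infty,0]$, $\eta=1$ on $[1,\infty)$ and $|\eta'|\leq2$. For a regular value $R>2$, let $U$ be the component of $\{\rho<R\}$ containing $W$, and put $\psi=2\eta(\rho)/(R-\rho)$. Where $\rho\geq1$ we have $2|\nabla\psi|\leq\psi^2$. On the fixed compact set $\{\rho\leq1\}$ we have $2|\nabla\psi|\leq12/(R-1)$, which is less than $\kappa$ for large $R$.
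\end{proof}

\subsection{The region inside a \texorpdfstring{$\mu$}{mu}-bubble}

\begin{proposition}\label{bubble}
If $n\leq7$, then $DW$ has a metric of positive scalar curvature.
\end{proposition}

\begin{proof}
Choose a smooth function $\chi\geq0$ on $U\setminus W$ that tends to $\infty$ at $\p W$ and vanishes where $\psi>0$. Then $h=\chi-\psi$ tends to $+\infty$ at $\p W$ and to $-\infty$ at $\p U$. Fix a smooth domain $\Omega_0$ with $W\Subset\Omega_0\Subset U$, and consider
\[\mathcal A(\Omega)=\mathcal H^{n-1}(\p^*\Omega)-\int(\mathbf 1_\Omega-\mathbf 1_{\Omega_0})\,h\]
on Caccioppoli sets with $\Omega\triangle\Omega_0\Subset U\setminus W$. For $n\leq7$ this functional has a minimizer $\Omega$ with smooth boundary; see \cite[Proposition 2.1]{Zhu} or \cite{CL}. The mean curvature of $\p\Omega$ for the outward normal $\nu$ is $H=h\geq-\psi$.

Let $v\geq0$ be smooth on $\Omega$ and vanish where $\psi=0$. For almost every $t>0$, comparison of $\Omega$ with $\Omega\setminus\{v>t\}$ gives
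\[\mathcal H^{n-1}(\p\Omega\cap\{v>t\})+\int_{\{v>t\}}\psi\leq\mathcal H^{n-1}(\{v=t\}).\]
Integrating in $t$ and using the coarea formula, we get the trace inequality
\begin{equation}\label{trace}
\int_{\p\Omega}v+\int_\Omega\psi v\leq\int_\Omega|\nabla v|.
\end{equation}
Take $v=\psi u^2$ with $u\in C^\infty(\Omega)$. Since $2\psi|u||\nabla u|\leq\frac12\psi^2u^2+2|\nabla u|^2$, we find
\[2\int_{\p\Omega}\psi u^2\leq\int_\Omega4|\nabla u|^2+(2|\nabla\psi|-\psi^2)u^2.\]
Together with \eqref{ineq}, this gives $c>0$ such that
\[\int_\Omega(4|\nabla u|^2+\kappa u^2)+2\int_{\p\Omega}Hu^2\geq c\int_\Omega u^2.\]

Put $c_n=4(n-1)/(n-2)>4$. By the usual trace theorem, for small $\epsilon>0$ the problem
\[-c_n\Delta u+\kappa u=\lambda u\ \text{ in }\Omega,\qquad c_n\p_\nu u+2(H-\epsilon)u=0\ \text{ on }\p\Omega\]
has positive first eigenvalue on every component of $\Omega$. Let $u>0$ be a first eigenfunction on each component. The metric $u^{4/(n-2)}g$ has positive scalar curvature, and the mean curvature of the boundary is $\epsilon u^{-2/(n-2)}>0$. The double of a compact manifold with these two properties has a metric of positive scalar curvature \cite[Theorem 5.7]{GL1}. Now apply \eqref{doubles} and Theorem \ref{bordism}.
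\end{proof}

\subsection{The index of the double}
In higher dimensions we use $\psi$ as a potential for the Dirac operator. The method is that of Cecchini \cite{Ce} and Cecchini--Zeidler \cite{CZ}, and goes back to the relative index of \cite{GL3}. We give the argument on a closed manifold.

\begin{proposition}\label{index}
In every dimension $n\geq5$, we have $\alpha(DW)=0$.
\end{proposition}

\begin{proof}
Take a compact smooth domain $\Omega$ with $\overline U\subset\Int\Omega$. Change $g$ outside $\overline U$ so that it is a product near $\p\Omega$. Let $\phi=\frac12\min\{\psi,\Lambda\}$ on $U$, and $\phi=\frac12\Lambda$ elsewhere. For large $\Lambda$, \eqref{ineq} gives $c>0$ with
\begin{equation}\label{pot}
\tfrac14\kappa+\phi^2-|\nabla\phi|\geq c\quad\text{almost everywhere on }\Omega.
\end{equation}

The Mishchenko bundle of $\hat X$ restricts to flat bundles $E_0$ and $E_1$ on the two halves of $D\Omega$. Parallel transport along the $\R$-factor identifies them over $\Omega\setminus W$, which contains the support of $\phi$. Let $S$ be the $Cl_n$-linear spinor bundle of $\Omega$. The spinor bundle of the second half is $S$ with the opposite grading and the opposite Clifford multiplication, and it is glued to the first by Clifford multiplication with the outward normal $\nu$. Thus a smooth twisted spinor on $D\Omega$ gives a pair $u=(u_0,u_1)$ of sections of $S\otimes E_0$ and $S\otimes E_1$, with $u_1=\nu\cdot u_0$ on $\p\Omega$. The Dirac operator sends it to $(Du_0,-Du_1)$. Define
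\[\mathcal Bu=(Du_0+\phi u_1,\,-Du_1+\phi u_0).\]
The added term is bounded, self-adjoint, odd and $Cl_n$-linear. So $\mathcal B$ has index $\alpha(D\Omega)$.

In the following computation, inner products take values in the coefficient algebra. We have
\[\int_\Omega|\mathcal Bu|^2=\int_\Omega\big(|Du_0|^2+|Du_1|^2+\phi^2|u|^2\big)+z+z^*,\]
where, by Green's formula,
\[z=\int_\Omega\langle Du_0,\phi u_1\rangle-\langle\phi u_0,Du_1\rangle
=-\int_\Omega\langle\nabla\phi\cdot u_0,u_1\rangle+\int_{\p\Omega}\phi\,\langle\nu\cdot u_0,u_1\rangle.\]
The boundary integrand is $\phi|u_1|^2\geq0$, so $z+z^*\geq-\int_\Omega|\nabla\phi||u|^2$. The Lichnerowicz formula on $D\Omega$ and \eqref{pot} now give $\int|\mathcal Bu|^2\geq c\int|u|^2$. Hence $\mathcal B$ is invertible and $\alpha(D\Omega)=0$. We conclude by \eqref{doubles}.
\end{proof}

\section{Admissible ends and Ricci-flat pieces}

We now assume that the ends are admissible.

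\subsection{Bordism of the groups at infinity}
Let $A'_j\subset A_j$ be generated by the standard generators outside $S_j$. Then $G'_j=P_j*A'_j$ is a retract of $G_j$, and it maps isomorphically onto the image of $G_j$ in $\pi$.

For $BA_j$ we take the Salvetti complex. It is the union of the coordinate tori $T^I$, where $I$ runs over the sets of pairwise commuting standard generators. Put $BG_j=BP_j\vee BA_j$, and define $B'=\coprod_jBG'_j\subset B$ in the same way. Forgetting the coordinates in $S_j$ gives a retraction $p:B\to B'$. We choose the map $B\to B\pi$ of Section \ref{model} to factor through $p$. The inclusion $s:B'\to B$ and the retraction then induce
\[\Sp_n(B\pi,B')\xrightarrow{\ s_*\ }\Sp_n(B\pi,B)\xrightarrow{\ p_*\ }\Sp_n(B\pi,B'),\qquad p_*s_*=\mathrm{id}.\]

Give each $T^I$ the product of the bounding spin structures on its circles. Suppose that $i\in I\cap S_j$, and let $F$ be a closed spin manifold of dimension $n-|I|$. Define
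\begin{equation}\label{block}
\R^2\times T^{I\setminus\{i\}}\times F\longrightarrow T,\qquad(re^{\sqrt{-1}\theta},t,y)\longmapsto((\theta,t),r),
\end{equation}
where $(\theta,t)\in T^I\subset BG_j$. This is well defined at $r=0$, because $p(\theta,t)$ does not depend on $\theta$. We call \eqref{block} a \emph{block}.

\begin{lemma}\label{kernel}
The kernel of $p_*:\Sp_n(B\pi,B)\to\Sp_n(B\pi,B')$ is generated by classes of blocks.
\end{lemma}

\begin{proof}
After composition with $p$, the map \eqref{block} is independent of $\theta$. Its truncation can then be pushed to height $1$ relative to the boundary. So blocks lie in the kernel.

The integral homology of $BA_j$ is free on the classes of the tori $T^I$, which are spin manifolds. By the Atiyah--Hirzebruch spectral sequence,
\[\Sp_*(BG_j)=\Sp_*(BP_j)\oplus\bigoplus_{I\neq\emptyset}\Sp_{*-|I|}\cdot[T^I].\]
The map $p$ kills the summands with $I\cap S_j\neq\emptyset$, since it collapses a bounding circle. It maps the sum of the others isomorphically to $\Sp_*(BG'_j)$.

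Let $p_*y=0$. By what we have just seen, $\p y\in\Sp_{n-1}(B)$ is a sum of classes $[T^I\times F]$ with $I\cap S_j\neq\emptyset$. Subtracting the corresponding blocks, we may assume $\p y=0$. Then $y$ comes from $\Sp_n(B\pi)$, and therefore $y=s_*p_*y=0$.
\end{proof}

\subsection{A covering of the double}
By van Kampen's theorem, $\Gamma$ is the fundamental group of a graph of groups with two vertex groups $\pi$ and edge groups $G'_1,\dots,G'_m$. In particular $\pi=\pi_1(W)$ injects into $\Gamma$. Let $X'$ be the covering of $DW$ corresponding to this subgroup.

\begin{lemma}\label{cover}
There is a proper map $X'\to T$ with $[X']=s_*p_*[X]$.
\end{lemma}

\begin{proof}
The universal covering of $DW$ consists of copies of the universal covering $\widetilde W$, arranged along the Bass--Serre tree. Fix the copy with stabilizer $\pi$. Its boundary components over $N_j$ are indexed by $\pi/G'_j$. Each boundary component bounds a branch of the tree of spaces, and different components bound disjoint branches. Dividing by $\pi$, we obtain
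\[X'=W\cup E_1\cup\dots\cup E_m,\]
where the $E_j$ are disjoint, $\p E_j=N_j$, and $E_j$ is the quotient of a branch by $G'_j$. The $G'_j$-covering of $N_j$ therefore extends over $E_j$, and so does its classifying map $N_j\to BG'_j$.

On $W$, use $f$ followed by the self-map of $T$ induced by $sp$. On $E_j$, use the extended classifying map together with a proper height function that equals $1$ on $N_j$ and exceeds $1$ elsewhere. The truncation of this map represents $s_*p_*[X]$.
\end{proof}

\begin{proposition}\label{decomp}
In Theorem \ref{A}, \textnormal{(2)} implies \textnormal{(3)}.
\end{proposition}

\begin{proof}
A metric of positive scalar curvature on $DW$ lifts to a complete metric of uniformly positive scalar curvature on $X'$. By Lemmas \ref{kernel} and \ref{cover}, the class $[X]-[X']$ is represented by finitely many blocks. By Lemma \ref{RF}, we may assume that in each block the factor $F$ is Ricci-flat or has positive scalar curvature. A block of the first kind is $\R^2\times Q$ with $Q=T^{I\setminus\{i\}}\times F$ Ricci-flat. On a block of the second kind, the product metric has uniformly positive scalar curvature. Let $Y_0$ be the union of $X'$ and the blocks of the second kind, and apply Proposition \ref{surgery}.
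\end{proof}

\section{Complete metrics and quadratic decay}

\subsection{The model metric}

\begin{lemma}\label{cigar}
Let $(Q^{n-2},g_Q)$ be closed and Ricci-flat. Then $\R^2\times Q$ has a complete, rotationally symmetric metric with $\kappa>0$ and $\kappa r^2\to(n-1)/n$, where $r$ is the distance to $\{0\}\times Q$.
\end{lemma}

\begin{proof}
The cigar metric $ds^2+\tanh^2\!s\,d\theta^2$ on $\R^2$ has Gauss curvature $K=2\cosh^{-2}s$. The function $y=2+\log\cosh s$ satisfies $\Delta y=K$ and $|\nabla y|=\tanh s$. Put
\[g=y^{2/(n-1)}\,(ds^2+\tanh^2\!s\,d\theta^2+g_Q).\]
The conformal factor is $w^{4/(n-2)}$ with $w=y^{(n-2)/(2n-2)}$. Hence
\[y^{2/(n-1)}\kappa_g=2K-\frac{4(n-1)}{n-2}\,\frac{\Delta w}{w}
=2K\Big(1-\frac1y\Big)+\frac{n}{n-1}\,\frac{\tanh^2s}{y^2}>0.\]
As $s\to\infty$, we have $r\sim\frac{n-1}{n}s^{n/(n-1)}$ and $\kappa_g\sim\frac n{n-1}s^{-2n/(n-1)}$.
\end{proof}

\subsection{Surgery without shortcuts}
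Infinitely many surgeries could create a path of finite length to infinity. To prevent this, we carry a $1$-Lipschitz function through each surgery.

\begin{lemma}\label{GL}
Let $(M,g)$ have $\kappa_g>0$, and let $\rho$ be $1$-Lipschitz on each component of $M$. Let $V\cong S^{n-q}\times D^q$ be a tube with $3\leq q\leq n$, and let $M'$ be obtained by replacing $V$ with $V'=D^{n-q+1}\times S^{q-1}$. For every $\epsilon\in(0,1)$ there are a metric $g'$ and a $1$-Lipschitz function $\rho'$ on $M'$, equal to $g$ and $\rho$ outside $V'$, such that on $V'$
\[\kappa_{g'}\geq(1-\epsilon)\min_V\kappa_g,\qquad\min_V\rho\leq\rho'\leq\max_V\rho.\]
\end{lemma}

\begin{proof}
We use the construction of Gromov and Lawson \cite{GL2}; see \cite{RS} for details and \cite[Section 1.3]{Gr} for the form that preserves a lower bound. It first bends $M\times\{0\}$, inside $V\times\R$, into a hypersurface of $M\times\R$ that ends in a product $\Sigma\times[0,L]$. Here $\Sigma$ is the boundary of the $\delta$-neighborhood of the surgery sphere, and $L$ is arbitrary. Scalar curvature is lost only in the initial bend, whose angle can be as small as we wish. The cylinder is then closed off by a handle. On the cylinder and the handle the scalar curvature is of order $\delta^{-2}$. This gives the bound on $\kappa_{g'}$.

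Let $a=\min_V\rho$ and $b=\max_V\rho$, and take $L>b-a$. Before the cylinder, let $\rho'$ be the composition of $\rho$ with the projection to $M$. On the cylinder put
\[\rho'(x,s)=\max\{a,\min\{\rho(x),b-s\}\},\]
and on the handle put $\rho'=a$. These definitions agree on the overlaps, and each is $1$-Lipschitz.
\end{proof}

\begin{proposition}\label{decay}
In Theorem \ref{A}, \textnormal{(3)} implies \textnormal{(4)}.
\end{proposition}

\begin{proof}
Let $M_0$ be the disjoint union in (3), and let $M_1,\dots,M_e=X$ be the results of the successive rounds.

\vspace{1mm}
\noindent\textbf{Step 1}: Find proper functions that vary little on every tube.

Let $t_0=|x|$ on each $\R^2\times Q_i$, and let $t_0$ be the distance to a base point on each component of $Y_0$. Given $t_k$ on $M_k$, extend it continuously across each new piece $V'$, with values in the interval $I_V=[\min_Vt_k,\max_Vt_k]$. On the $i$-th added sphere give it the value $i$. This defines a proper function $t_{k+1}$ on $M_{k+1}$.

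Only finitely many of the intervals $I_V$, taken over all rounds, meet a given bounded set. So we can choose $0=s_0<s_1<\cdots$ with $s_{i+1}\geq s_i+2$, such that every $I_V$ meeting $[0,s_i]$ lies in $[0,s_{i+1}]$. Let $\varphi$ be a diffeomorphism of $[0,\infty)$, equal to the identity near $0$, with $\varphi'\leq1$ and $\varphi(s_i)=i$. Then each $\varphi(I_V)$ has length at most $2$.

\vspace{1mm}
\noindent\textbf{Step 2}: Construct the metrics.

We claim that $M_k$ has a metric with $\kappa>0$ and a $1$-Lipschitz function $\rho_k$ such that
\begin{equation}\label{induct}
\sup|\rho_k-\varphi\circ t_k|<\infty,\qquad\liminf_{x\to\infty}\kappa(x)\rho_k(x)^2\geq\frac{n-1}{n}.
\end{equation}
For $k=0$, use the given metric on $Y_0$. On $\R^2\times Q_i$, pull back the metric of Lemma \ref{cigar} by the radial diffeomorphism that makes $r=\varphi(|x|)$. Then $\rho_0=\varphi\circ t_0$ has the required properties.

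To pass from $k$ to $k+1$, apply Lemma \ref{GL} to the $i$-th tube with $\epsilon=2^{-i}$. Give the added spheres the unit round metric, and put $\rho_{k+1}=\varphi\circ t_{k+1}$ on them. By Step 1 and \eqref{induct}, the oscillation of $\rho_k$ on the tubes is uniformly bounded, while its values on them tend to infinity. The estimates of Lemma \ref{GL} therefore give \eqref{induct} for $k+1$.

The function $\rho_e$ is proper and $1$-Lipschitz on $X$. Hence the final metric is complete, and $d(x_0,x)\geq\rho_e(x)-\rho_e(x_0)$. Statement (4) now follows from \eqref{induct}.
\end{proof}

\section{Proofs of Theorem \ref{A} and the corollaries}

\begin{proof}[Proof of Theorem \ref{A}]
Propositions \ref{decomp} and \ref{decay} give $(2)\Rightarrow(3)\Rightarrow(4)$, and (4) contains (1). Proposition \ref{index} gives $(1)\Rightarrow(5)$. For $n\leq7$, Proposition \ref{bubble} gives $(1)\Rightarrow(2)$. The Gromov--Lawson--Rosenberg conjecture for $\Gamma$, applied to $DW$, gives $(5)\Rightarrow(2)$.
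\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
(a) Here $B\Gamma$ is a graph with two vertices and $m$ edges. Taking the preimages of the midpoints of the last $m-1$ edges gives
\[\Sp_n(B\Gamma)\cong\Sp_n\oplus(\Sp_{n-1})^{m-1},\qquad[DW]\longmapsto(0,[N_2],\dots,[N_m]).\]
There is a corresponding splitting of $KO_n(B\Gamma)$, and the assembly map of a free group is injective. Since $\sum_j[N_j]=0$, it follows that $\alpha(DW)=0$ if and only if every $\alpha(N_j)$ vanishes. The condition is therefore necessary, by $(1)\Rightarrow(5)$.

Conversely, suppose that it holds. By Lemma \ref{RF}, each $N_j$ is spin bordant to a manifold $F_j$ of positive scalar curvature, possibly empty. Then $[DW]$ is represented by the union of the $S^1\times F_j$, $j\geq2$, with bounding spin structures on the circles. Theorem \ref{bordism} gives (2), and hence (1).

(b) Here $\Gamma=\pi$, and $DW$ bounds $W\times[-1,1]$ over $B\pi$. So $DW$ is bordant over $B\Gamma$ to a round sphere. Theorem \ref{bordism} gives (2), and hence (1).
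\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The manifold $X\times J^k$ has the core $W\times J^k$, with the same groups $\pi$, $G_j$ and $\Gamma$. The double of this core is $DW\times J^k$, whose index corresponds to $\alpha(DW)$ under Bott periodicity. Necessity thus follows from $(1)\Rightarrow(5)$. Conversely, Stolz \cite{St2} proved that if the assembly map is injective and $\alpha(DW)=0$, then $DW\times J^k$ has positive scalar curvature for some $k$. We apply $(2)\Rightarrow(1)$ to $X\times J^k$.
\end{proof}

\end{document}
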